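\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Divisors on $\Mbar_{0,n}$ that are nef on families with few nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

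\begin{abstract}
We consider the cone of divisors on $\Mbar_{0,n}$ of nonnegative degree on all generically smooth families with at most $k$ nodes in each fiber, and determine which cones occur as its linear sections as $n$ grows. In particular, for large $n$ nefness is undecidable on the moduli space of stable $n$-pointed rational curves with at most one node.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space $\Mbar_{0,n}$ of stable $n$-pointed rational curves over $\C$ is a smooth projective variety, stratified by the number of nodes. A divisor that defines a morphism has nonnegative degree on every complete one-parameter family of curves, so the study of morphisms from $\Mbar_{0,n}$ begins with the linear inequalities that such families satisfy. Conformal blocks give many of these inequalities \cite{Fakh}. For instance, Alexeev, Gibney and Swinarski obtain extremal rays of the symmetric nef cone from $\mathfrak{sl}_2$ \cite{AGS}.

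The F-conjecture \cite{GKM,KM} predicted a finite combinatorial test for nefness. It holds for $n\le 8$ \cite{KM,FM}, but Alexeev has recently disproved it for large $n$ \cite{Ale1,Ale2}. One may still hope for some other test, at least for families whose degenerations are mild. We show that there is none for such families, and we determine exactly how complicated the answer can be.

By a \emph{family} we mean a nonconstant morphism $C\to\Mbar_{0,n}$, from a smooth connected projective curve, whose image meets $M_{0,n}$. It is \emph{$k$-nodal} if each of its fibers has at most $k$ nodes. Let $\Nef_k(\Mbar_{0,n})\subset\Pic(\Mbar_{0,n})_\R$ be the cone of classes of nonnegative degree on all $k$-nodal families. Thus
\[
\Nef(\Mbar_{0,n})\subset\Nef_{n-3}(\Mbar_{0,n})\subset\cdots\subset\Nef_1(\Mbar_{0,n}).
\]
A divisor is nef if and only if it is nef on the boundary and lies in $\Nef_{n-3}$. At the other end, let $U_n\subset\Mbar_{0,n}$ be the open set of curves with at most one node. It has the same Picard group as $\Mbar_{0,n}$, and its boundary strata are affine. So $\Nef_1$ is the nef cone of $U_n$, that is, the cone of classes nonnegative on every complete curve in $U_n$.

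Recall that a subset of $\Z^r$ is \emph{recursively enumerable} if some algorithm lists its elements.

\begin{theorem}\label{main}
Fix $k\ge1$. For a subset $\cK\subset\R^r$ the following are equivalent.
\begin{enumerate}
\item For some $n\ge4$ there is an injective linear map $\iota:\R^r\to\Pic(\Mbar_{0,n})_\R$, defined over $\Q$, with $\cK=\iota^{-1}\Nef_k(\Mbar_{0,n})$.
\item For all sufficiently large $n$ there is such a map with
\[
\cK=\iota^{-1}\Nef_k(\Mbar_{0,n})=\iota^{-1}\Nef_1(\Mbar_{0,n}).
\]
\item $\cK$ contains no line, and $\cK=\{x:\langle v,x\rangle\ge0\text{ for all }v\in\Sigma\}$ for a recursively enumerable set $\Sigma\subset\Z^r$.
\end{enumerate}
\end{theorem}

For fixed $k$ and each sufficiently large $n$, it follows (Corollary \ref{cor}) that:
\begin{itemize}
\item no algorithm decides whether a divisor lies in $\Nef_k(\Mbar_{0,n})$;
\item $\Nef_k(\Mbar_{0,n})$ is not semialgebraic, and so not polyhedral;
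\item there are divisors $D,D'$ for which the least $t$ with $D+tD'\in\Nef_k(\Mbar_{0,n})$ is a noncomputable real number.
\end{itemize}

Our result falls short of the nef cone of $\Mbar_{0,n}$ itself. The proof needs $n$ to be large compared with $k$, and we do not settle whether nefness on the whole space is decidable (Question \ref{open}). We make no attempt to estimate $n$.

The closest earlier work is \cite{Ale1}, which shows that one particular finite list of inequalities fails to describe the nef cone. We do not use that theorem, but like it we exploit quadruples of marks with constant cross-ratio. Gibney and Maclagan give polyhedral bounds for the nef cone \cite{GM}. Moriwaki considers divisors on $\Mbar_g$ that are nonnegative on all curves \emph{meeting} the locus with at most one node, and finds a polyhedral cone \cite{Mor}.

Theorem \ref{main} is a universality statement in the spirit of Mn\"ev and Vakil \cite{Mnev,Vakil}, and several ingredients have a history. The classes of $(-2)$-curves on blow-ups at points of a cubic are governed by the group law \cite{Har}. In the theory of Painlev\'e equations these curves appear at integral values of the parameters \cite{Sakai,ST}. Defining the integers by the existence of functions on curves goes back to Denef \cite{Denef}. Lemma \ref{staudt} is a finite form of von Staudt's construction, and heights on ultraproducts are used as in the theory of globally valued fields \cite{GVF}. The new points are that a complete curve in an arbitrary quasi-projective variety can be encoded by a $1$-nodal family, and that a bound on the number of nodes turns an approximate numerical condition into an exact one.

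\smallskip
\textit{Outline of paper:}
Section \ref{divisors} collects facts about divisors and families, and proves that (1) implies (3). In Section \ref{integers} we construct a quasi-projective variety $W$ whose complete curves enumerate $\Sigma$. Section \ref{collinear} shows how collinear triples record linear relations. In Section \ref{models} we turn a complete curve in $W$ into a $1$-nodal family, and in Section \ref{recover} we go in the opposite direction. Section \ref{sections} completes the proof and gives the consequences.

\section{Divisors and families on the moduli space}\label{divisors}

In Section \ref{classes} we recall standard facts, for which we refer to \cite{Keel,AC}. In Section \ref{families} we prove two elementary lemmas about $k$-nodal families.

\subsection{Divisor classes and cross-ratios}\label{classes}
We call one mark $\infty$, place it at infinity, and write $x_a$ for the affine coordinate of any other mark $a$. Boundary divisors $\Delta_I$ are indexed by the side $I$ not containing $\infty$. A curve with $j$ nodes lies on exactly $j$ of them. For any two marks $a,b\ne\infty$, the cotangent class at $\infty$ is
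\begin{equation}\label{psi}
\psi=\sum_{I\ni a,b}\Delta_I .
\end{equation}
Suppose a family is given near $p\in C$ by regular functions $x_a$, not all with the same value at $p$. Then $p$ maps to $\Delta_I$ if and only if $I$ is an equivalence class for congruence of the $x_a$ modulo some power of the maximal ideal of $p$.

Given distinct points $p_1,\dots,p_4\in\Pro^1$, choose vectors $\hat p_1,\hat p_2$ representing $p_1,p_2$ so that $\hat p_1+\hat p_2$ represents $p_3$. The \emph{cross-ratio} $[p_1,p_2,p_3,p_4]$ is the scalar $\lambda$ such that $\hat p_1+\lambda\hat p_2$ represents $p_4$. The cross-ratio of four marks extends to a morphism $\Mbar_{0,n}\to\Pro^1$, and has order $0$, $1$ or $-1$ along each boundary divisor. In particular, on any family
\begin{equation}\label{ratio}
\deg\frac{x_a-x_b}{x_a-x_c}=\sum_{\substack{I\ni a,b\\ I\not\ni c}}\Delta_I\cdot C=\psi\cdot C-\sum_{I\ni a,b,c}\Delta_I\cdot C .
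\end{equation}
All $\Delta_I\cdot C$ are nonnegative, and a cross-ratio is a product of at most two ratios of this kind. Hence $\psi\cdot C>0$, and every cross-ratio has degree at most $2\psi\cdot C$.

\subsection{Families with few nodes}\label{families}
Forgetting marks does not create nodes, so it takes a $k$-nodal family to a $k$-nodal family or to a constant map. One can also add marks.

\begin{lemma}\label{lift}
After a finite base change, a $1$-nodal family in $\Mbar_{0,n}$ lifts to a $1$-nodal family in $\Mbar_{0,n+1}$. One may require the cross-ratio of the new mark with three given marks to be constant.
\end{lemma}

\begin{proof}
Let $X=C\times_{\Mbar_{0,n}}\Mbar_{0,n+1}$ be the total space. Only finitely many points of $X$ represent curves with more than one node, namely the nodes and marks of the singular fibers. The cross-ratio is a morphism $X\to\Pro^1$ of degree one on the general fiber of $X\to C$. A general fiber of $X\to\Pro^1$ avoids the finite set and contains no marked section. Take the normalization of a component that dominates $C$.
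\end{proof}

\begin{lemma}\label{easy}
The cone $\Nef_k(\Mbar_{0,n})$ contains no line, and is defined by a recursively enumerable set of integral linear inequalities. So \textup{(1)} implies \textup{(3)} in Theorem \ref{main}.
\end{lemma}

\begin{proof}
The case $n=4$ is trivial, so let $n\ge5$. A general complete intersection curve is $1$-nodal. Thus if $D$ and $-D$ lie in the cone, then $D\cdot H^{n-4}=0$ for all ample $H$. Polarizing gives $D^2\cdot H^{n-5}=0$, and $D=0$ by the Hodge index theorem.

Being $k$-nodal is an open condition. By spreading out and specializing, every $k$-nodal family has the class of one defined over $\overline\Q$. An algorithm can list the irreducible curves in $\Mbar_{0,n}$ over $\overline\Q$, test which strata they meet, and compute their classes.
\end{proof}

\section{Complete curves with prescribed degrees}\label{integers}

In Section \ref{cubic} we give a family of open surfaces that contain complete curves only for integer values of the parameter. In Section \ref{W} we combine it with the solution of Hilbert's tenth problem.

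\subsection{Nine points on a cuspidal cubic}\label{cubic}
The smooth locus of the cubic $y^2z=x^3$ is parametrized by $u\mapsto(u:1:u^3)$. A divisor $\sum m_i[u_i]$ of degree $3d$ on this locus has class $\cO(d)$ if and only if $\sum m_iu_i=0$. Put $b=10^{10}$, and let $p_1,\dots,p_9$ be the points with parameters
\[
u_1=b+\theta/2,\qquad u_2=b-\theta/2,\qquad u_i=b+10^i\quad(3\le i\le9).
\]
The integer $N=\sum u_i$ does not depend on $\theta$.

When the nine points are distinct, let $X_\theta$ be their blow-up, with exceptional curves $E_i$ and line class $H$. The strict transform $\Gamma$ of the cubic is anticanonical, and $\Gamma^2=0$.

\begin{lemma}\label{nine}
\begin{enumerate}
\item If $X_\theta\setminus\Gamma$ contains a complete curve, then $\theta\in\Z$.
\item If $\theta=mN$ for a positive integer $m$, then $X_\theta\setminus\Gamma$ contains a complete curve. Every irreducible one has class
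\[
\Xi_m=3mH-(m-1)E_1-(m+1)E_2-m(E_3+\dots+E_9).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let an irreducible complete curve disjoint from $\Gamma$ have class $dH-\sum m_iE_i$. It is not an $E_i$, so $d\ge1$. Restriction to $\Gamma$ and adjunction give
\[
\textstyle\sum m_i=3d,\qquad\sum m_iu_i=0,\qquad d^2-\sum m_i^2\ge-2 .
\]
The integers $\mu_i=3m_i-d$ therefore satisfy $\sum\mu_i=0$ and $\sum\mu_i^2\le18$. In particular $|\mu_i|\le4$ and $|m_1-m_2|\le2$. The relation $3\sum m_iu_i=0$ reads
\begin{equation}\label{period}
dN+\tfrac32(m_1-m_2)\theta+\sum_{i\ge3}\mu_i10^i=0,
\end{equation}
where the last sum has absolute value less than $N/2$. Hence $m_1\ne m_2$. Since $\sum m_iu_i=0$ makes $(m_1-m_2)\theta/2$ an integer, we obtain (1).

Let $\theta=mN$, so that the nine points are distinct. The last sum in \eqref{period} is now a multiple of $N/2$, so it vanishes. As $|\mu_i|\le4$, this forces $\mu_3=\dots=\mu_9=0$. Then $m_3=\dots=m_9=d/3$ and $m_1+m_2=2m_3$, so $m_1-m_2$ is even. By \eqref{period} we get $m_1-m_2=-2$ and $d=3m$. Thus the class is $\Xi_m$.

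It remains to produce a curve. We have $\Xi_m^2=-2$ and $\cO(\Xi_m)|_\Gamma\cong\cO_\Gamma$, so $\chi(\Xi_m)=0$. By Serre duality, $H^2(\Xi_m)=H^2(\Xi_m-\Gamma)=0$. Therefore $H^1(\Xi_m)$ surjects onto $H^1(\cO_\Gamma)\ne0$, and $\Xi_m$ is effective. An effective divisor in this class has a component other than $\Gamma$, because $\Xi_m^2\ne0$. That component is disjoint from $\Gamma$, because $\Xi_m\cdot\Gamma=\Gamma^2=0$.
\end{proof}

Let $\Theta\subset\mathbb A^1$ be the open set where the nine points are distinct and no three are collinear. It contains all positive multiples of $N$, since a line through three of the points would give a complete curve with $d=1$. The surfaces $X_\theta\setminus\Gamma$ are the fibers of a quasi-projective variety $\theta:\mathcal X\to\Theta$ over $\Q$. Let
\[
\alpha,\beta:\mathcal X\to\Pro^1
\]
be the projections from $p_3$ and from $p_1$ to the line $y=0$.

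A complete curve in $\mathcal X$ lies in a fiber of $\theta$. The map $\alpha$ is nonconstant on it, since exceptional curves and strict transforms of lines all meet $\Gamma$. On a curve of class $\Xi_m$,
\begin{equation}\label{degrees}
\deg\alpha=2m,\qquad\deg\beta=2m+1 .
\end{equation}

\subsection{The variety $W$}\label{W}
We use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Davis}: for every recursively enumerable $\Sigma'\subset\Z^s$ there is a polynomial $\Phi(m,t)$ with integer coefficients such that $m\in\Z^s$ lies in $\Sigma'$ if and only if $\Phi(m,t)=0$ for some integer vector $t$.

\begin{proposition}\label{enumerate}
Let $\Sigma\subset\Z^r$ be recursively enumerable. There is a reduced quasi-projective $\Q$-scheme $W$, with morphisms $\beta_1^\pm,\dots,\beta_r^\pm:W\to\Pro^1$, having the following properties. For every nonconstant map from a smooth connected projective complex curve to $W$, all the $\beta_j^\pm$ are nonconstant on the curve, and the vector
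\[
(\deg\beta_j^+-\deg\beta_j^-)_{1\le j\le r}
\]
is a positive multiple of an element of $\Sigma$. Every element of $\Sigma$ arises in this way.
\end{proposition}

\begin{proof}
Let $\Sigma'$ be the set of $m=(m_j^\pm)\in\Z_{>0}^{2r}$ such that $(1/m_j^+-1/m_j^-)_j$ is a positive multiple of an element of $\Sigma$. It is recursively enumerable. Every $v\in\Sigma$ occurs: write $v_j=v_j^+-v_j^-$ with positive integers $v_j^\pm$, and let $m_j^\pm$ be their total product divided by $v_j^\pm$. Choose a polynomial $\Phi$ for $\Sigma'$.

A point of $W$ consists of
\begin{itemize}
\item a point $(m,t)$ of the affine hypersurface $\Phi=0$;
\item for each coordinate $\xi$ of $(m,t)$, points $P_\xi,P_\xi'\in\mathcal X$ with
\[
\xi-\theta(P_\xi)+\theta(P_\xi')\in\{0,1,\dots,N-1\};
\]
\item points $Q_j^\pm\in\mathcal X$ with $\theta(Q_j^\pm)=Nm_j^\pm$;
\end{itemize}
subject to the condition that $\alpha$ takes the same value at all these points of $\mathcal X$. Put $\beta_j^\pm=\beta(Q_j^\pm)$.

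Along a nonconstant map from a projective curve, the affine coordinates are constant, so one of the points of $\mathcal X$ moves. Then the common value of $\alpha$ moves, and hence all the points move. By Lemma \ref{nine}(1), every $\xi$ is an integer. So $m\in\Sigma'$. By Lemma \ref{nine}(2) and \eqref{degrees},
\[
\deg\beta_j^\pm=\Big(1+\frac1{2m_j^\pm}\Big)\deg\alpha,
\]
which gives the first assertions.

Conversely, let $(m,t)$ be an integer zero of $\Phi$. We can satisfy the conditions on $\theta$ using only positive multiples of $N$. In each of the corresponding fibers of $\mathcal X$ choose a complete curve. These curves are finite over $\Pro^1$ by $\alpha$. The normalization of a one-dimensional component of their fiber product is the required curve.
\end{proof}

\section{Linear relations from collinear triples}\label{collinear}

The class of a family tells us which cross-ratios are constant, but not what the constants are. The lemma of this section shows that this is enough to recover linear relations, up to a change of coefficients that respects sums and products.

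Let $T\subset\C$ be a finite set containing $0,\pm1$, and let $F$ be a field. We call $\sigma:T\to F$ a \emph{partial homomorphism} if $\sigma(1)=1$ and $\sigma$ respects every sum and every product of two elements of $T$ whose value lies in $T$.

Let $E$ be a complex vector space and $S\subset E$ a nonempty finite set of nonzero, pairwise nonproportional vectors. Let $\mathcal R$ be a finite list of relations $\sum c_is_i=0$ with $c_i\in T$ and $s_i\in S$. Let $A$ consist of the nonzero vectors among the $\pm cs$, for $c\in T$ and $s\in S$, and among the partial sums of the relations and their negatives. In $E\oplus\C e\oplus\C f$ put
\begin{equation}\label{Omega}
\Omega=S\cup\{f\}\cup\{e-cf:c\in T\}\cup\{u+e,\ u+f,\ u+e-f:u\in A\}.
\end{equation}
These vectors are pairwise nonproportional, and $\Omega\cap E=S$.

\begin{lemma}\label{staudt}
Let $\varphi$ map $\Omega$ to the set of lines in an $F$-vector space. Suppose that three distinct elements of $\Omega$, not all in $S$, are linearly dependent if and only if their images are. Then there are a partial homomorphism $\sigma:T\to F$ and generators $\hat e,\hat f,\hat s$ of $\varphi(e),\varphi(f),\varphi(s)$, for $s\in S$, such that
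\[
\varphi(e-cf)=\langle\hat e-\sigma(c)\hat f\rangle,\qquad\varphi(s+e)=\langle\hat s+\hat e\rangle,
\]
and $\sum\sigma(c_i)\hat s_i=0$ for each relation in $\mathcal R$.
\end{lemma}

\begin{proof}
Fix $s\in S$. Any two elements of $\Omega$ form an independent triple with one of $e,f,s+e$, so $\varphi$ is injective. Choose $\hat e,\hat f$ with $\varphi(e-f)=\langle\hat e-\hat f\rangle$, and define $\sigma$ by the first displayed formula. It is injective, and fixes $0$ and $1$.

For $u\in A$, the triple $u+e,u+f,e-f$ is dependent. Hence there is a unique vector $\hat u$ with
\[
\varphi(u+e)=\langle\hat u+\hat e\rangle,\qquad\varphi(u+f)=\langle\hat u+\hat f\rangle .
\]
The vectors $\hat u,\hat e,\hat f$ are independent. For any $s\in S$, the line $\varphi(s)$ lies in $\langle\hat s,\hat e\rangle\cap\langle\hat s,\hat f\rangle$, so $\hat s$ generates it. We put $\hat0=0$.

\emph{Products.} Suppose that $u,cu\in A$ with $c\in T$ and $c\ne1$. The dependent triples $e,u+e,cu+e$ and $f,u+f,cu+f$ show that $\widehat{cu}$ is a multiple of $\hat u$. The dependent triple $cu+e,u+f,e-cf$ then gives
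\[
\widehat{cu}=\sigma(c)\hat u .
\]
Taking $u=c's$ shows that $\sigma$ respects products. Since it is injective, $\sigma(-1)=-1$. Consequently
\[
\varphi(u+e-f)=\langle\hat u+\hat e,\hat f\rangle\cap\langle\hat e,-\hat u+\hat f\rangle=\langle\hat u+\hat e-\hat f\rangle .
\]

\emph{Sums.} Let $u'=cs$, and suppose that $u$ and $u+u'$ lie in $A\cup\{0\}$. We claim that $\widehat{u+u'}$ equals $w=\hat u+\hat u'$. This is already known if one of $u,u',u+u'$ is zero, so assume that none is.

The vector $u+u'+e$ lies in the span of $u+e$ and $s$, and in the span of $u+e-f$ and $u'+f$. The corresponding planes
\[
\langle\hat u+\hat e,\hat s\rangle,\qquad\langle\hat u+\hat e-\hat f,\hat u'+\hat f\rangle
\]
are distinct, because $u+e,s,u'+f$ are independent. Both contain the nonzero vector $w+\hat e$. Thus $\widehat{u+u'}+\hat e=\lambda(w+\hat e)$ with $\lambda\ne0$, and in particular $w,\hat e,\hat f$ are independent. Interchanging $e$ and $f$, and using $-u+e-f$, gives $\widehat{u+u'}+\hat f=\mu(w+\hat f)$. Subtracting, we find $\lambda=\mu=1$, which proves the claim.

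The claim with $u=c's$ shows that $\sigma$ respects sums. Applied to the successive partial sums of a relation, it gives $\sum\sigma(c_i)\hat s_i=0$.
\end{proof}

\section{Families with one node}\label{models}

In this section and the next we fix $k\ge1$, a reduced quasi-projective $\Q$-scheme $W$, and morphisms $\beta_1,\dots,\beta_q:W\to\Pro^1$ with $q\ge1$. To each map $C\to W$ on which all the $\beta_j$ are nonconstant we attach a $1$-nodal family. Its properties are listed in Proposition \ref{model}.

\subsection{Equations}\label{equations}
Choose a projective compactification $Y$ of $W$ over $\Q$ to which the $\beta_j=(a_j:b_j)$ extend. Let $\mathcal I$ be the ideal sheaf of $Y\setminus W$, and put $J=3^k+1$. For a sufficiently high power $L$ of an ample line bundle:
\begin{itemize}
\item a basis $y=(y_0,\dots,y_h)$ of $H^0(L)$ embeds $Y$ as an intersection of quadrics;
\item every section of $L^2$ is $Q(y,y)$ for a bilinear form $Q$;
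\item the sheaves $\mathcal I^iL^2$, for $1\le i\le J$, and $L^2\otimes\beta_j^*\cO(-1)$ are globally generated.
\end{itemize}
We fix three finite lists of bilinear forms with integer coefficients:
\begin{itemize}
\item forms $R_l$ whose zero set in $\Pro^h\times\Pro^h$ is the diagonal copy of $Y$;
\item for each $i$, a column $V_i$ of forms giving generators of $\mathcal I^iL^2$;
\item for each $j$, columns $P_{jl}$ of two forms giving $(\tau_{jl}a_j,\tau_{jl}b_j)$, where the $\tau_{jl}$ generate $L^2\otimes\beta_j^*\cO(-1)$.
\end{itemize}

\subsection{Sections on a curve}\label{curve}
Let $C\to W$ be as above, and let $M$ be the pullback of $L^2$. Choose general invertible complex matrices $G,G',G_i,H_j$ and general scalars $t_{jl}$. On $C$ define
\begin{gather*}
z=Gy,\qquad w=G'y,\qquad u_i=G_iV_i(y,y),\\
\binom{s_j}{s_j'}=H_j\sum_lt_{jl}P_{jl}(y,y),\qquad s_j''=s_j+s_j' .
\end{gather*}
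Let $\mathcal Z=\{z_0,\dots,z_h,z_0+z_1,\dots,z_0+z_h\}$, and define $\mathcal W$ in the same way from $w$. Let $S\subset H^0(C,M)$ consist of the products of an element of $\mathcal Z$ with an element of $\mathcal W$, the entries of the $u_i$, and the $s_j,s_j',s_j''$. Let $E$ be its span.

Consider the zero divisors of the elements of $\mathcal Z$ and $\mathcal W$, of the entries of the $u_i$, and of the sections $\sum_lt_{jl}\tau_{jl}$, together with the three fibers of $\beta_j$ on which $s_j,s_j',s_j''$ vanish. All of them move in base point free systems. For the $u_i$ this is because $C$ maps into $W$. So for general choices they are pairwise disjoint. It follows that the elements of $S$ are pairwise nonproportional, and that
\begin{equation}\label{same}
\text{the elements of $S$ vanishing at a given point do so to the same order.}
\end{equation}

Any bilinear form can be expanded as $Q(y,y)=Q(G^{-1}z,G'^{-1}w)$, a linear combination of the $z_aw_b$. Let $\mathcal R$ be the following list of linear relations among elements of $S$:
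\begin{itemize}
\item $(z_0+z_a)w_b=z_0w_b+z_aw_b$ and $z_a(w_0+w_b)=z_aw_0+z_aw_b$;
\item the expansions of $R_l(y,y)=0$ and of the formulas defining $u_i,s_j,s_j'$;
\item $s_j''=s_j+s_j'$.
\end{itemize}

Let $T_0$ consist of the $t_{jl}$ and the entries of our matrices and of their inverses. Consider the coefficients of $\mathcal R$, the entries of each product of one of the matrices with its inverse, and the powers $c^i$ with $c\in T_0$ and $i\le J$. These are given by fixed integer polynomials in the members of $T_0$. Fix a way of evaluating the polynomials by additions and multiplications, starting from $0,\pm1$ and $T_0$. Let $T$ be the set of all numbers that occur. Any partial homomorphism on $T$ then commutes with these polynomials.

\subsection{The model family}
A double cover of $C$ branched along a reduced member of $|2M|$ increases $h^0(M)$ by one. After two such covers, which preserve \eqref{same}, we may assume $h^0(M)\ge\dim E+2$. Choose general $e,f\in H^0(M)$, and form $\Omega\subset H^0(M)$ by \eqref{Omega}. Then
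\begin{equation}\label{disjoint}
\text{$v\in\Omega\setminus S$ has no common zero with any other $v'\in\Omega$.}
\end{equation}
Indeed, if $v,v'$ are independent modulo $E$, they are a general pair of sections. Otherwise some $v'-cv$ is a fixed nonzero element of $E$, and $v$ is a general section.

\begin{definition}
Let $\ell$ be a general linear functional on $H^0(M)$. The \emph{model family} has marks $\Omega\cup\{o,\infty\}$, and is given by the sections
\[
x_v=v/\ell(v)\quad(v\in\Omega),\qquad x_o=0
\]
of $M$, together with the section at infinity. We write $D_j$ for the pullback of a point by the cross-ratio $[s_j,s_j',s_j'',o]$.
\end{definition}

In the language of \cite{Fakh,AGS}, $D_j$ is the $\mathfrak{sl}_2$ conformal blocks divisor of level one with weight one at these four marks and weight zero elsewhere.

\begin{proposition}\label{model}
The model family is $1$-nodal, and its number of marks is bounded independently of $C$. One has $D_j\cdot C=\deg\beta_j|_C$. If it meets $\Delta_I$, then either
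\begin{enumerate}
\item $I=\Omega\cap\Lambda$ for a two-dimensional subspace $\Lambda\subset H^0(M)$; or
\item $I=\{o\}\cup\{v\in\Omega:v(p)=0\}$ for some $p\in C$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sizes of $S$, $T$ and $\mathcal R$ are bounded in terms of the data of Section \ref{equations}, and hence so is that of $\Omega$. The mark $v$ is represented by the vector $(v,\ell(v))$. So $[s_j,s_j',s_j'',o]=-s_j/s_j'$, which is a M\"obius transform of $\beta_j$.

Let $\Lambda$ range over the planes spanned by two elements of $\Omega$. For $p\in C$, let $\Lambda_p\subset\Lambda$ be the line of sections that vanish at $p$ to higher order than the general one. Let $\Pi\subset C$ be the finite set of zeros of elements of $\Omega$ and of nonzero vectors in the intersections $\Lambda\cap\Lambda'$, for $\Lambda\ne\Lambda'$.

If $p\notin\Pi$ the lines $\Lambda_p$ are distinct, so vanishing on two of them is a condition of codimension two on $\ell$. As $C$ is a curve, a general $\ell$ vanishes on at most one $\Lambda_p$ for each $p\notin\Pi$, and on none for $p\in\Pi$. Note that for distinct $a,b\in\Omega\cap\Lambda$, the section $x_a-x_b$ spans $\Lambda\cap\ker\ell$.

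Suppose $p\notin\Pi$. No $x_v$ vanishes at $p$, and $x_a(p)=x_b(p)$ exactly when $\ell$ vanishes on $\langle a,b\rangle_p$. So at most one set of marks collides. It has the form (1), and all differences within it are proportional. The fiber thus has at most one node.

Suppose $p\in\Pi$. Then $\ord_p(x_a-x_b)=\min(\ord_pa,\ord_pb)$ for all $a\ne b$ in $\Omega$. So the only possible collision is the set (2). By \eqref{same} and \eqref{disjoint}, it is a proper subset of $\Omega\cup\{o\}$, and all differences within it vanish to the same order. Again there is at most one node.
\end{proof}

\section{Recovering a curve from a family}\label{recover}

Fix a model family in $\Mbar_{0,n}$, and let $B$ be the sum of the boundary divisors that it does \emph{not} meet. In this section we prove the following.

\begin{theorem}\label{gap}
There is an $\epsilon>0$ such that every $k$-nodal family $C'$ with $B\cdot C'<\epsilon\,\psi\cdot C'$ admits a morphism $\gamma:C'\to W$ with $D_j\cdot C'=\deg(\beta_j\circ\gamma)$ for all $j$.
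\end{theorem}

Consider the functions on $M_{0,n}$
\[
\rho_s=[s,e,s+e,o]\quad(s\in S),\qquad\sigma_c=[e,f,e-f,e-cf]\quad(c\in T\setminus\{0,1\}),
\]
and put $\sigma_0=0$, $\sigma_1=1$. Let $\mathcal V\subset M_{0,n}$ be the closed subset defined by the finitely many equations which say that:
\begin{enumerate}
\item[(a)] $c\mapsto\sigma_c$ is a partial homomorphism;
\item[(b)] $\sum\sigma_{c_i}\rho_{s_i}=0$ for each relation $\sum c_is_i=0$ in $\mathcal R$;
\item[(c)] $[s_j,s_j',s_j'',o]=-\rho_{s_j}/\rho_{s_j'}$ for each $j$;
\item[(d)] the matrix $(\rho_{z_aw_b})_{0\le a,b\le h}$ has rank one.
\end{enumerate}
Theorem \ref{gap} is the combination of Lemmas \ref{small} and \ref{complete}.

\subsection{Families of small degree on $B$}

\begin{lemma}\label{small}
There is an $\epsilon>0$ such that the generic point of every family $C'$ with $B\cdot C'<\epsilon\,\psi\cdot C'$ maps to $\mathcal V$.
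\end{lemma}

\begin{proof}
Suppose not. Then there are families $C_\nu$, with generic points outside $\mathcal V$, such that $B\cdot C_\nu/\psi\cdot C_\nu\to0$. Fix a nonprincipal ultrafilter on the indices, and let $K$ be the ultraproduct of the fields $\C(C_\nu)$. Put
\[
F=\Big\{(g_\nu)\in K:\lim\frac{\deg g_\nu}{\psi\cdot C_\nu}=0\Big\},
\]
where limits are taken along the ultrafilter and constants have degree zero. The degree of a sum or product is at most the sum of the degrees, and $\deg g^{-1}=\deg g$. So $F$ is a subfield. The families give distinct elements $x_v\in K$, with $x_o=0$. We show that this $K$-point satisfies (a)--(d). Then so does the generic point of some $C_\nu$, a contradiction.

Let $g$ be an invertible function on $M_{0,n}$ that is constant on the model family. Each point of the model lies on at most one boundary divisor, so $g$ has order zero along every $\Delta_I$ that the model meets. Thus the divisor of $g$ is supported on $B$, and $\deg g|_{C_\nu}=O(B\cdot C_\nu)$. Therefore
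\begin{equation}\label{unit}
\text{units that are constant on the model take values in $F$.}
\end{equation}

Let $a,b,c\in\Omega$ be distinct. If they are dependent, then $(x_a-x_b)/(x_a-x_c)$ is constant on the model, so it lies in $F$. Suppose they are independent and not all in $S$. By Proposition \ref{model} and \eqref{disjoint}, every $\Delta_I$ with $I\ni a,b,c$ is a component of $B$. By \eqref{ratio} the ratio does not lie in $F$.

So Lemma \ref{staudt} applies to $\varphi(v)=\langle(x_v,1)\rangle$ in the $F$-vector space $K\oplus F\subset K^2$. The generators it provides also represent the marks in $\Pro^1(K)$. Write $\bar v\in F^\times x_v$ for the first coordinate of $\hat v$. The definition of the cross-ratio gives
\[
\sigma_c=\sigma(c),\qquad\rho_s=-\bar s/\bar e,\qquad[s_j,s_j',s_j'',o]=-\bar s_j/\bar s_j',
\]
where the last formula uses $\hat s_j''=\hat s_j+\hat s_j'$. This proves (a), (b) and (c).

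For (d), note that the model meets only two divisors $\Delta_I$ with $I\ni o,z_0w_0$, namely those given by $I_1=\{o\}\cup z_0\mathcal W$ and $I_2=\{o\}\cup\mathcal Zw_0$. By \eqref{psi}, after interchanging the roles of $z$ and $w$ if necessary,
\[
\lim\frac{\Delta_{I_1}\cdot C_\nu}{\psi\cdot C_\nu}\ge\frac12 .
\]
Fix $a\ge1$ and put $r_b=\rho_{z_aw_b}/\rho_{z_0w_b}$. By \eqref{ratio} the degree of $x_{z_0w_0}/x_{z_aw_0}$ on $C_\nu$ is at least $\Delta_{I_1}\cdot C_\nu$, so $r_0\notin F$.

For $\zeta\in\mathcal Z$, the unit $x_{\zeta w_b}x_{z_0w_0}/(x_{z_0w_b}x_{\zeta w_0})$ is constant on the model. Apply \eqref{unit} with $\zeta=z_a$ and with $\zeta=z_0+z_a$, and use (b). We obtain
\[
r_b=\lambda r_0,\qquad1+r_b=\mu(1+r_0)
\]
with $\lambda,\mu\in F$. Since $1$ and $r_0$ are independent over $F$, we get $\lambda=\mu=1$. So $r_b$ does not depend on $b$, which is (d).
\end{proof}

\subsection{The bound on the number of nodes}

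\begin{lemma}\label{complete}
Let $C'$ be a $k$-nodal family whose generic point maps to $\mathcal V$. Then there is a morphism $\gamma:C'\to W$ with $D_j\cdot C'=\deg(\beta_j\circ\gamma)$ for all $j$.
\end{lemma}

\begin{proof}
A point $p\in C'$ lies on at most $k$ boundary divisors, and a cross-ratio has order $0$ or $\pm1$ along each. Hence
\begin{equation}\label{few}
\text{zero and the orders at $p$ of all cross-ratios form a set of size less than $J$.}
\end{equation}

Let $c\in T_0$ be nonzero. By (a), each of $\sigma_c,\sigma_c^2,\dots,\sigma_c^J$ is a cross-ratio or $1$. By \eqref{few}, $\sigma_c$ has order zero everywhere, so it is constant. Applying $\sigma$ to the entries of $G,G',G_i,H_j$ therefore gives constant matrices $G^\sigma,G'^\sigma,G_i^\sigma,H_j^\sigma$. By the choice of $T$ they are invertible, and $\sigma$ commutes with taking their inverses.

By (d) we may write $\rho_{z_aw_b}=(G^\sigma\eta)_a(G'^\sigma\eta')_b$ for nonzero vectors $\eta,\eta'$ of rational functions on $C'$. By the choice of $T$, the equations (b) give
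\begin{equation}\label{transfer}
R_l(\eta,\eta')=0,\qquad\rho_{u_i}=G_i^\sigma V_i(\eta,\eta'),\qquad
\binom{\rho_{s_j}}{\rho_{s_j'}}=H_j^\sigma\sum_l\sigma_{t_{jl}}P_{jl}(\eta,\eta'),
\end{equation}
where $\rho_{u_i}$ is the column of the $\rho_s$ for $s$ an entry of $u_i$. The first equations say that $\eta$ and $\eta'$ define the same point of $Y$. We obtain a morphism $\gamma:C'\to Y$. Its image meets $W$, since the $\rho_{u_i}$ are nonzero.

Fix $p\in C'$, and let $\delta$ be the order at $p$ of the ideal generated by $\mathcal I$. Let $\mu$ be the least order of an entry of $\eta$ plus the least order of an entry of $\eta'$. The forms $V_i$ generate $\mathcal I^iL^2$, and $G_i^\sigma$ is constant and invertible. So the least order of an entry of $\rho_{u_i}$ is $\mu+i\delta$. These entries are cross-ratios, and $i$ runs from $1$ to $J$. By \eqref{few} we get $\delta=0$. Thus $\gamma(C')\subset W$.

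Finally, the last equation of \eqref{transfer} shows that $\rho_{s_j}/\rho_{s_j'}$ is a M\"obius transform of $\beta_j\circ\gamma$ with constant coefficients. The formula for $D_j\cdot C'$ follows from (c).
\end{proof}

\section{Linear sections of the cones $\Nef_k$}\label{sections}

We now put the preceding sections together, and then derive the statements listed in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (2) implies (1), and (1) implies (3) by Lemma \ref{easy}. Assume (3). Take $W$ and the $\beta_j^\pm$ from Proposition \ref{enumerate}, and choose a model family for each nonconstant map $C\to W$.

Number the marks of each model, and call the tuple $(n,\psi,B,(D_j^\pm))$ its \emph{type}. Since $n$ is bounded, only finitely many types occur. The conclusion of Theorem \ref{gap} depends only on the type, so one $\epsilon$ works for all of them. As $\cK$ is a closed convex cone containing no line, there is a rational linear form $\lambda$ with
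\[
\epsilon\lambda(x)\ge2\sum_j|x_j|\qquad\text{for all }x\in\cK .
\]
For each type $\tau$ define, on the corresponding moduli space,
\[
D_\tau(x)=\sum_jx_j(D_j^+-D_j^-)+\lambda(x)B .
\]

Let $x\in\cK$, and let $C'$ be a $k$-nodal family. Suppose first that $B\cdot C'\ge\epsilon\,\psi\cdot C'$. Since $0\le D_j^\pm\cdot C'\le2\psi\cdot C'$, we have $D_\tau(x)\cdot C'\ge0$. Otherwise Theorem \ref{gap} and Proposition \ref{enumerate} show that the vector $((D_j^+-D_j^-)\cdot C')_j$ is zero or a positive multiple of an element of $\Sigma$. As $\lambda(x)B\cdot C'\ge0$, again $D_\tau(x)\cdot C'\ge0$. So every $D_\tau(x)$ lies in $\Nef_k$.

Let $x\notin\cK$, and choose $v\in\Sigma$ with $\langle v,x\rangle<0$. Proposition \ref{enumerate} gives a curve in $W$ realizing $v$. Its model $C$, of type $\tau$ say, is $1$-nodal and has $B\cdot C=0$. By Proposition \ref{model}, $D_\tau(x)\cdot C<0$.

Now let $n$ be at least the sum of the numbers of marks of all the types. Give the types disjoint sets of marks, with forgetful maps $\pi_\tau$, and put
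\[
\iota(x)=\sum_\tau\pi_\tau^*D_\tau(x).
\]
If $x\in\cK$, then $\iota(x)\in\Nef_k(\Mbar_{0,n})$. If $x\notin\cK$, start with the model $C$ just found, and add the remaining marks one at a time by Lemma \ref{lift}. Within each other type, give every mark after the third a constant cross-ratio with the first three. The result is a $1$-nodal family that covers $C$ and is contracted by all the other forgetful maps. So $\iota(x)\notin\Nef_1(\Mbar_{0,n})$.

This proves the equalities in (2). The kernel of $\iota$ is a linear subspace contained in $\cK$, so $\iota$ is injective.
\end{proof}

\begin{corollary}\label{cor}
Fix $k\ge1$. For every sufficiently large $n$:
\begin{enumerate}
\item membership of integral classes in $\Nef_k(\Mbar_{0,n})$ is undecidable;
\item $\Nef_k(\Mbar_{0,n})$ is not semialgebraic;
\item there are integral divisors $D,D'$ and a noncomputable real number $\omega$ such that $D+tD'\in\Nef_k(\Mbar_{0,n})$ if and only if $t\ge\omega$.
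\end{enumerate}
\end{corollary}

\begin{proof}
Let $\mathcal H$ be a recursively enumerable set of positive integers with undecidable membership. Let $\cK\subset\R^3$ be the cone of real polynomials in $X$ of degree at most two that are nonnegative on $\mathcal H$. It contains no line, since $\mathcal H$ is infinite. Apply Theorem \ref{main}, scaling $\iota$ so that it is integral, and put
\[
D(t)=\iota\big(2(X-t)^2-1\big).
\]
For an integer $t$, the class $D(t)$ lies in $\Nef_k$ if and only if $t\notin\mathcal H$. This proves (1). If the cone were semialgebraic, the set of real $t$ with $D(t)\in\Nef_k$ would be a finite union of points and intervals. Then $\mathcal H$ would be decidable, which proves (2).

For (3), let $\omega=\sum_{m\in\mathcal H}2^{-m}$, which is not computable. The cone $\{(s,t):s\ge0,\ t\ge\omega s\}$ is defined by $s\ge0$ and the inequalities $t\ge\omega's$, where $\omega'$ runs over the finite subsums. Apply Theorem \ref{main}, with $D=\iota(1,0)$ and $D'=\iota(0,1)$.
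\end{proof}

\begin{remark}
In Theorem \ref{gap}, the bound on the number of nodes is used only in Lemma \ref{complete}. There it keeps the curve $\gamma$ away from $Y\setminus W$. This step cannot be dropped from our argument, because the integrality in Lemma \ref{nine} concerns only curves disjoint from $\Gamma$. We therefore leave open:
\end{remark}

\begin{question}\label{open}
Is there an algorithm that decides whether a divisor on $\Mbar_{0,n}$ is nef? Is there one that decides whether it is semiample?
\end{question}

\end{document}
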